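\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tri}{tri}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
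\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Squarefree discriminants on a Lagrangian Grassmannian and the second moment of $2$-Selmer groups of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that when elliptic curves over $\Q$ are ordered by height, the
second moment of the size of the $2$-Selmer group exists and equals $15$,
as conjectured by Poonen and Rains. The upper bound is due to Bhargava,
Shankar and Swaminathan, whose matching lower bound was conditional on a
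tail estimate. We prove the lower bound unconditionally, using a squarefree
sieve on the cone over a Lagrangian Grassmannian and Poitou--Tate duality.
\end{abstract}
\tableofcontents

\section{Introduction}

The goal of this paper is to determine the second moment of the size of
the $2$-Selmer group in the family of all elliptic curves over $\Q$. The
main obstacle is a problem about squarefree values of a discriminant.

Every elliptic curve over $\Q$ has a unique model $E_b\colon y^2=x^3+Ax+B$
in which $b=(A,B)\in\Z^2$ is \emph{minimal}, meaning that no prime satisfies
both $p^4\mid A$ and $p^6\mid B$. We put
\[
\Ht(E_b)=\Ht(b)=\max(4|A|^3,27B^2),\qquad \Delta(b)=-4A^3-27B^2.
\]
Poonen and Rains \cite[Conjecture 1.1]{PR} predict that for a prime $\ell$,
the average of $(\#\Sel_\ell E)^m$ is $\prod_{i=1}^m(\ell^i+1)$. Bhargava
and Shankar proved this for $m=1$ and $\ell=2,3,5$ in \cite{BS,BS3,BS5}. For
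$\ell=m=2$, Bhargava, Shankar and Swaminathan \cite[Theorem 1.1]{BSS} proved
that the upper limit of the average is at most $15$, and that this bound is
attained if one assumes a certain tail estimate.

Our result holds in the \emph{large families} of \cite{BS}. Such a family
$\cF$ is cut out by conditions $b\in\cF_p$ at all primes, and possibly by a
condition on the sign of $\Delta$. Each $\cF_p$ is a closed set of minimal
pairs in $\{b\in\Z_p^2\mid\Delta(b)\neq0\}$, with positive measure and
boundary of measure zero. For all but finitely many $p$, it must contain
every $b$ with $p^2\nmid\Delta(b)$.

\begin{theorem}
\label{theo:main}
Let $\cF$ be the family of all elliptic curves over $\Q$, or any large
family. Then
\[
\lim_{X\to\infty}
\frac{\sum_{E\in\cF,\ \Ht(E)<X}(\#\Sel_2E)^2}{\#\{E\in\cF\mid\Ht(E)<X\}}=15.
\]
\end{theorem}

Thus $\#\Sel_2E$ has mean $3$ and variance $6$. To our knowledge, this is
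the first case with $m>1$ in which the value predicted by Poonen and Rains
is established for the family of all elliptic curves over $\Q$. We take the
upper bound from \cite{BSS}. Our contribution is the lower bound, whose proof
does not use the results of that paper.

Let $W$ be the affine cone over the variety of Lagrangian subspaces of the
symplectic space $2\otimes2\otimes2$. A point $w\in W$ gives rise to three
binary quartic forms with the same invariants, and hence with a common
discriminant $\Delta(w)$. We will see that the orbits of $\PGL_2^3$ on $W$
parametrise triples of $2$-Selmer elements with sum zero. To pass from
integral points to Selmer elements, we need the following tail estimate.

\begin{theorem}
\label{theo:tail}
For $M\geq3$, we have
\[
\limsup_{Y\to\infty}\frac{1}{Y^5}\,
\#\{w\in W(\Z)\mid |w|\leq Y,\ p^2\mid\Delta(w)\text{ for some prime }p>M\}
=O\left(\frac1M\right).
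\]
The implied constant is absolute.
\end{theorem}

Following Bhargava \cite{BEk}, one distinguishes \emph{strong} divisibility
by $p^2$, which is forced by the reduction of $w$ modulo $p$, from
\emph{weak} divisibility, which is not. The strong case is a condition of
codimension two, and is the subject of Ekedahl's geometric sieve \cite{Ek}.
In \cite{BEk}, the weak case is reduced to the strong one by moving inside a
rational orbit. Bhargava, Shankar and Wang \cite{BSW} treat polynomial
discriminants differently: they lift a weakly divisible polynomial to a
special orbit with trivial cohomology class, and show that such orbits are
rare. Oller \cite{Oller} carries this out for all ADE families over number
fields. Neither method applies directly to $W$. Its orbits have arbitrary
cohomology classes, and the move that makes a weakly divisible point strongly
divisible may only be defined over $\Q_p(\sqrt p)$.

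Our main observation is that we can make this move anyway. It changes the
class of the orbit by a class ramified at $p$. Poitou--Tate duality, combined
with the reciprocity law for the Brauer group, shows that such a local change
is always realised globally. Weakly divisible orbits are then, up to a
constant, no more numerous than strongly divisible ones.

Several ingredients have precedents. On one affine chart, $W$ is a
reformulation of the parametrisation of \cite{Swa,BSS}, and Poisson summation
is also used in \cite{BSS}. Our local move is the square root of the one in
\cite{BSW} and \cite[Lemma 3.3]{Oller}. The use of quadratic forms to compare
Selmer conditions goes back to \cite{PR,KMR}. For a geometric sieve on
another homogeneous variety, see \cite{BHB}.

In Section \ref{sec:prelim} we introduce $W$ and classify its rational
orbits. Section \ref{sec:construct} contains the duality argument. In Section
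\ref{sec:reduction} we set up measures and bound the number of orbits in the
cusps. In Section \ref{sec:counting} we count integral points of $W$ and prove
a geometric sieve for them. Both theorems are deduced in Section
\ref{sec:final}.

\subsection{Notation}

We write $V$ for the space of binary quartic forms and $\cB$ for the affine
plane with coordinates $(A,B)$. The loci where $\Delta\neq0$ are denoted by
$V^\circ$, $\cB^\circ$ and $W^\circ$. The space of symmetric $4\times4$
matrices is $\Sym_4$. Tensor and exterior powers of $\R^2$ carry their
standard Euclidean norms $|\cdot|$. We write $\cS_M$ for the set consisting
of $\infty$ and the primes $p\leq M$. The subgroup of unramified classes in
$H^1(\Q_p,E[2])$ is $H^1_{\ur}$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Binary quartic forms}
\label{subs:quartics}

We recall some standard facts; see \cite[\S3]{BS}, \cite{ON} and
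\cite[\S4]{PR}. The group $\PGL_2$ acts on $V$ by
$(gf)(u)=\det(g)^2f(g^{-1}u)$. If $I,J$ are the usual invariants of $f$, we
put $b(f)=(-I/3,-J/27)$. The discriminant of $f$ is then $\Delta(b(f))$.

Let $F$ be a field of characteristic zero and let $b\in\cB^\circ(F)$. The
quartics with invariants $b$ form a single $\PGL_2(\ol F)$-orbit, and their
stabilisers are canonically isomorphic to $E_b[2]$. Each such $f\in V(F)$ has
a class $\delta(f)\in H^1(F,E_b[2])$. This identifies the
$\PGL_2(F)$-orbits with the zeros of the obstruction map
\[
q\colon H^1(F,E_b[2])\to H^1(F,\PGL_2)\subset\Br(F)[2].
\]
We have $\delta(f)=0$ if and only if $f$ has a root in $\PP^1(F)$. The class
$\delta(f)$ lies in the image of $E_b(F)/2E_b(F)$ if and only if $f$ is
\emph{soluble}, that is, if the curve $z^2=f(x,y)$ has an $F$-point.

For $F=\Q_v$, the map $q=q_v$ is an $\F_2$-valued quadratic form whose polar
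form is the local Tate pairing. The image of $E_b(\Q_v)/2E_b(\Q_v)$ is its own
orthogonal complement, and $q_v$ vanishes on it. For odd $p$, the subgroup
$H^1_{\ur}$ is also its own orthogonal complement.

\subsection{The Lagrangian cone}

Let $L=\Z e_1\oplus\Z e_2$ with its standard alternating form. It induces a
split symmetric form on $D=L\otimes L$ and a unimodular alternating form
$\langle\cdot,\cdot\rangle$ on $U=L\otimes L\otimes L=L\otimes D$. Let $\LG$ be
the Grassmannian of Lagrangians in $U$, and let $W\subset\wedge^4U$ be the
affine cone over it, which has dimension $11$. Over a principal ideal domain,
a point of $W$ is a multiple of $u_1\wedge\dots\wedge u_4$, where the $u_i$
are a basis of a Lagrangian summand $\Lambda$.

The group $G=\PGL_2^3$ acts on $W$, with $(g_1,g_2,g_3)$ acting by
\[
(\det g_1\det g_2\det g_3)^{-2}\,\wedge^4(g_1\otimes g_2\otimes g_3).
\]
Let $H\cong\SO(D)/\mu_2$ be the product of the last two factors. Fix a basis
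$d_1,\dots,d_4$ of $D$, and for $u\in L$ put
$\xi(u)=\bigwedge_j(u\otimes d_j)$. We define a quartic $f_1(w)$ by
\[
\xi(u)\wedge w=f_1(w)(u)\cdot\xi(e_1)\wedge\xi(e_2).
\]
Permuting the three factors of $U$ cyclically, we get two more quartics
$f_2(w)$ and $f_3(w)$, and $f_i(gw)=g_if_i(w)$. For $w\neq0$, we have
$f_2(w)(u)=0$ exactly when $\Lambda$ meets $L\otimes u\otimes L$
non-trivially, and similarly for $f_1$ and $f_3$. We say that $w$
\emph{lies over} $f_1(w)$.

Over a field, the points with $a:=f_1(w)(e_1)\neq0$ are the points
\[
w=(a,T):=a\bigwedge_j(e_2\otimes d_j+e_1\otimes Td_j),
\]
where $T$ is a self-adjoint operator on $D$. For these we have
$f_1(w)=a\det(x-yT)$. The group $H$ fixes $a$ and acts on $T$ by conjugation.

Let $f\in V(F)$ have $a=f(e_1)\neq0$. Put $K=F[x]/f(x,1)$, and let
$\tau\colon K\to F$ take the coefficient of $x^3$ in the basis $1,x,x^2,x^3$.
The form $\tau(\alpha\beta)$ on $K$ is non-degenerate and vanishes on the span
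of $1$ and $x$. Hence $K$ is isometric to $D_F$, and multiplication by $x$
gives a point $(a,T)$ over $f$. We call the points obtained in this way
\emph{standard}.

\begin{lemma}
\label{lemma:standard}
Let $w\in W(F)$ be standard, and suppose that $f_1(w)$ is separable and has a
root in $F$. Then $f_2(w)$ and $f_3(w)$ both have a root in $\PP^1(F)$.
\end{lemma}
\begin{proof}
There is a vector $d\in D_F$ such that $d$ and $Td$ span an isotropic plane
$\Pi$. Then $e_2\otimes d+e_1\otimes Td$ lies in $\Lambda\cap(L\otimes\Pi)$.
The isotropic planes of $D_F$ form the two families $u\otimes L$ and
$L\otimes u$, so one of $f_2,f_3$ has a root. The reflection in a rational
eigenvector of $T$ commutes with $T$ and exchanges the two families. Applying
it to $d$ gives a root of the other quartic.
\end{proof}

\subsection{Rational orbits}

\begin{prop}
\label{prop:orbits}
The quartics $f_1(w),f_2(w),f_3(w)$ have the same invariants $\pi(w)\in\cB$.
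Let $F$ have characteristic zero, let $b\in\cB^\circ(F)$, and write
$\delta_i(w)=\delta(f_i(w))$.
\begin{enumerate}
\item If $\pi(w)=b$, then
$\Stab_G(w)=\{(s_1,s_2,s_3)\in E_b[2]^3\mid s_1+s_2+s_3=0\}$. In particular,
$\Stab_H(w)\cong E_b[2]$.
\item The map $(\delta_1,\delta_2,\delta_3)$ identifies the $G(F)$-orbits on
$\pi^{-1}(b)(F)$ with the triples in $H^1(F,E_b[2])$ which have sum zero and
satisfy $q(\delta_i)=0$ for all $i$.
\item Let $f\in V(F)$ have invariants $b$. The map $\delta_2$ identifies the
$H(F)$-orbits over $f$ with the classes $\delta$ such that
$q(\delta)=q(\delta+\delta(f))=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We first work over $\ol F$. Two self-adjoint operators with the same separable
characteristic polynomial have orthonormal eigenbases. After changing the sign
of one eigenvector if necessary, we see that they are $\SO(D)$-conjugate.
Hence $H$ is transitive on the fibres of $f_1$ over $V^\circ$, and $G$ is
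transitive on the fibres of $b\circ f_1$ over $\cB^\circ$.

It follows that the coordinates of $b\circ f_2$ are rational functions of
$(A,B)=b\circ f_1$. They are polynomials, because the standard points show
that $b\circ f_1$ is surjective. By homogeneity,
$b\circ f_2=(\alpha A,\beta B)$ with $\alpha,\beta\in\Q$. The cyclic symmetry
gives $\alpha^3=\beta^3=1$, so $\alpha=\beta=1$.

The group $\Stab_H(a,T)$ consists of the even sign changes of an eigenbasis of
$T$, modulo $\pm1$, so it has order $4$. Its elements lift to elements of
$\SO(D)$ with square $1$. On the other hand, an involution lying in a single
factor of $H$ lifts to elements with square $-1$. Therefore $\Stab_H(w)$
projects isomorphically to the stabilisers of $f_2$ and $f_3$, and it is the
graph of an automorphism of $E_b[2]$. This automorphism varies algebraically
over the irreducible variety $W^\circ$. The generic fibre of $\pi$ is
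geometrically irreducible, so the monodromy of $E_b[2]$ over $W^\circ$ is all
of $\GL_2(\F_2)$, and the automorphism must be the identity. Thus
$\Stab_G(w)$ contains the elements $(0,s,s)$ and their cyclic permutations.
As it has order $16$, the first item follows.

Now choose a quartic over $F$ with invariants $b$, a rational root and $a\neq0$.
By Lemma \ref{lemma:standard}, a standard point $w_0$ over it has
$\delta_1=\delta_2=\delta_3=0$. The $G(F)$-orbits correspond to the kernel of
$H^1(F,\Stab_G(w_0))\to H^1(F,G)$, and this is the second item. The third
follows from the second, since the first projection
$\Stab_G(w)(F)\to E_b[2](F)$ is surjective.
\end{proof}

If $w$ and $hw$ are $F$-points with $h\in H(\ol F)$, then
$\delta_2(hw)-\delta_2(w)$ is the class of the cocycle
$\sigma\mapsto h^{-1}\sigma(h)\in\Stab_H(w)$.

\begin{defi}
A point $w\in W^\circ(F)$ is \emph{soluble} if all three $f_i(w)$ are soluble.
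A point $w\in W(\Q)$ is \emph{irreducible} if $\Delta(w)\neq0$ and no $f_i(w)$
has a root in $\PP^1(\Q)$.
\end{defi}

Let $\tri(E)$ be the number of ordered triples of non-zero elements of
$\Sel_2E$ with sum zero. By Proposition \ref{prop:orbits}, $\tri(E_b)$ is the
number of irreducible, everywhere locally soluble $G(\Q)$-orbits with
invariants $b$. Moreover,
\begin{equation}
\label{eq:tri}
(\#\Sel_2E)^2=\tri(E)+3\,\#\Sel_2E-2.
\end{equation}

\begin{lemma}
\label{lemma:proper}
For every place $v$, the groups $G(\Q_v)$ and $H(\Q_v)$ act properly on
$W^\circ(\Q_v)$, and solubility is locally constant. The maps
\[
G(\Q_v)\backslash W^\circ(\Q_v)\to\cB^\circ(\Q_v),\qquad
H(\Q_v)\backslash W^\circ(\Q_v)\to V^\circ(\Q_v)
\]
are covering maps with finite fibres. In particular, the orbits above a
compact set all meet one compact subset of $W^\circ(\Q_v)$.
\end{lemma}
\begin{proof}
The map $G\times W^\circ\to W^\circ\times_{\cB}W^\circ$ is finite \'etale, and
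so is its analogue for $H$. Hence the actions are proper and the orbits are
open in their fibres. The maps $\pi$ and $f_1$ are smooth on $W^\circ$, so the
two maps in the statement are local homeomorphisms of Hausdorff spaces. The
form $q_v$ is split, so by Proposition \ref{prop:orbits} the size of a fibre
depends only on $\#H^1(\Q_v,E_b[2])$ and, in the second case, on whether $f$
has a root. These are locally constant by Krasner's lemma. Finally, solubility
of a separable quartic is an open and closed condition.
\end{proof}

\subsection{Integral structures}
\label{subs:integral}

\begin{defi}
Let $k$ be a field of characteristic different from $2$ and $3$. A point
$w\in W(k)$ is \emph{ordinary} if, over $\ol k$, the form $f_1(w)$ is non-zero
with at least three distinct roots, and $\dim\Lambda\cap(u\otimes D)\leq1$ for
all $u\neq0$. For $p\geq5$, a point of $W(\Z_p)$ is \emph{ordinary at $p$} if
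its reduction is ordinary.
\end{defi}

For $w=(a,T)$, the second condition says that $T$ has a cyclic vector. The
points which are not ordinary form a closed $G$-stable cone $Z\subset W$ over
$\Z[1/6]$, on which $\Delta$ vanishes.

\begin{lemma}
\label{lemma:codim}
The cone $Z_k$ has codimension at least $2$ in $W_k$. At an ordinary point with
$\Delta=0$, the differential of $\Delta$ is non-zero.
\end{lemma}
\begin{proof}
The locus $f_1=0$ lies in the two distinct irreducible Schubert divisors
$f_1(e_1)=0$ and $f_1(e_2)=0$. We may therefore work with points $(a,T)$.
Symmetric matrices of rank at most $2$ have codimension $3$, so the operators
$T$ without a cyclic vector have codimension $2$. If $T$ has a cyclic vector,
then $1,T,T^2,T^3$ are independent. So are the differentials of
$\operatorname{tr}T,\dots,\operatorname{tr}T^4$, and hence the map $f_1$ is
smooth at $(a,T)$. It remains to note that the quartics with fewer than three
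distinct roots have codimension $2$, and that the discriminant hypersurface in
$V$ is smooth away from them.
\end{proof}

We will use the following normal form. Let $p\geq5$, and let $w\in W(\Z_p)$ be
such that $f_1(w)$ is non-zero modulo $p$. After a change of basis in the
first factor of $U$, we have $w=(a,T)$ with $a$ a unit and $T$ integral. If
$f_1(w)$ has exactly three distinct roots modulo $p$, Hensel's lemma gives a
$T$-stable orthogonal decomposition into planes
\begin{equation}
\label{eq:block}
D_{\Z_p}=D_0\oplus D_1,\qquad T|_{D_0}=c+T_0,\qquad
v_p(\Delta(w))=v_p(\det T_0).
\end{equation}
Here $T_0$ has trace zero and is nilpotent modulo $p$, while $T|_{D_1}$ has
distinct eigenvalues modulo $p$. The point is ordinary at $p$ if and only if
$T_0\not\equiv0\pmod p$. A quartic whose reduction is zero or has fewer than
three distinct roots has discriminant divisible by $p^2$. Consequently, every
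$w\in W(\Z_p)$ with $v_p(\Delta(w))\leq1$ is ordinary at $p$.

\begin{lemma}
\label{lemma:neighbours}
Let $p\geq5$, and let $\oO$ be the ring of integers of an unramified extension
$F/\Q_p$. Let $f\in V(\oO)$ be separable, with non-zero reduction having no
root of multiplicity $\geq3$. There are at most $1+2\lfloor v_p(\Delta)/2\rfloor$
cosets $\PGL_2(\oO)g$ in $\PGL_2(F)$ with $gf\in V(\oO)$. If $F=\Q_p$ and
$v_p(\Delta)\leq1$, then $f$ is soluble.
\end{lemma}
\begin{proof}
A non-trivial coset corresponds to a vertex of the Bruhat--Tits tree at some
distance $r\geq1$ from the origin, and hence to a point of $\PP^1(\oO/p^r)$. In
an affine coordinate $x$ around that point, $gf$ is integral exactly when
$p^{2r}\mid f(x)$ and $p^r\mid f'(x)$. This forces $p^{2r}\mid\Delta$. Also,
$x$ reduces to one of at most two double roots, and by Hensel's lemma for $f'$
that root determines $x$ modulo $p^r$.

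If $v_p(\Delta)\leq1$, the reduction of $z^2=f$ is a smooth curve of genus one
or a geometrically irreducible curve with one node. It has a smooth
$\F_p$-point, which lifts.
\end{proof}

A quartic over $\ol\F_p$ is zero or has a triple root if and only if both its
invariants vanish. So if $w\in W^\circ(\Q_p)$ is integral and ordinary at $p$,
the lemma applies to all three $f_i(w)$.

\section{Constructing orbits}
\label{sec:construct}

In this section we start from ordinary points whose discriminant is divisible
by $p^2$, and construct points over the same quartic that are not ordinary.
We begin with the local construction.

\begin{prop}
\label{prop:local}
Let $p\geq5$, and let $w\in W(\Z_p)$ be ordinary at $p$ with $\Delta(w)\neq0$.
Put $f=f_1(w)$ and $\nu=v_p(\Delta(w))$.
\begin{enumerate}
\item The classes $\delta_1(w),\delta_2(w),\delta_3(w)$ are unramified.
\item If $\nu\leq1$, every class in $H^1_{\ur}$ equals $\delta_2(w')$ for some
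$w'\in W(\Z_p)$ over $f$.
\item If $\nu=2$, there is a ramified class $\eta$ such that every class in
$\eta+H^1_{\ur}$ equals $\delta_2(w')$ for some $w'\in W(\Z_p)$ over $f$ which
is not ordinary at $p$.
\item If $\nu\geq3$, the $H(\Q_p)$-orbit of $w$ contains a point of $W(\Z_p)$
which is not ordinary at $p$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $w=(a,T)$ with $a$ a unit. Let $F$ be the maximal
unramified extension of $\Q_p$, with ring of integers $\oO$.

Since $T$ has a cyclic vector modulo $p$, the module $D_{\oO}$ is free of rank
one over $\oO[T]$. Its form is then $(\alpha,\beta)\mapsto\tau(\gamma\alpha\beta)$
for a unit $\gamma\in\oO[T]$, which is a square by Hensel's lemma. So $w$ is
standard over $F$. The form $f$ has a simple root modulo $p$, and hence a root
in $F$. The first item now follows from Lemma \ref{lemma:standard}.

Next, let $w_0\in W(\Z_p)$ be any point over $f$ with
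$\Stab_H(w_0)(F)\subset H(\oO)$. By Lang's theorem and Hensel's lemma, every
unramified cocycle with values in this stabiliser has the form
$\sigma\mapsto h^{-1}\sigma(h)$ with $h\in H(\oO)$. Therefore:
\begin{equation}
\label{eq:twist}
\text{every class in $\delta_2(w_0)+H^1_{\ur}$ comes from a point of
$W(\Z_p)\cap H(\oO)w_0$.}
\end{equation}
If $\nu\leq1$, Lemma \ref{lemma:neighbours} applied to $f_2$ and $f_3$ allows
us to take $w_0=w$. This proves the second item.

Suppose that $\nu\geq2$, and consider the decomposition \eqref{eq:block}. The
reduction of $T_0$ is non-zero, nilpotent and self-adjoint, so its kernel is
isotropic. Hence $D_0$ is a hyperbolic plane. In a suitably ordered hyperbolic
basis,
\[
T_0=\begin{pmatrix}0&\alpha\\ \beta&0\end{pmatrix},\qquad
v_p(\alpha)=0,\quad v_p(\beta)=\nu.
\]
Let $\lambda(s)\in\SO(D)$ act as $\operatorname{diag}(s,s^{-1})$ on $D_0$ and
trivially on $D_1$. Conjugation by $\lambda(s)$ replaces $(\alpha,\beta)$ by
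$(s^2\alpha,s^{-2}\beta)$. If $\nu\geq3$, the point $\lambda(p)w$ proves the
fourth item.

If $\nu=2$, put $w_0=\lambda(\sqrt p)w$. This is a point of $W(\Z_p)$, and it
is not ordinary, since its block $T_0$ is
\[
p\begin{pmatrix}0&\alpha\\ \beta/p^2&0\end{pmatrix}.
\]
The last matrix has distinct eigenvalues modulo $p$. Thus $D_{\oO}$ is the
direct sum of the eigenlines of the operator of $w_0$. It follows that
$E_b[2]$ is unramified and that $\Stab_H(w_0)(F)\subset H(\oO)$. The difference
$\delta_2(w_0)-\delta_2(w)$ is represented by
$\sigma\mapsto\lambda(\sigma(\sqrt p)/\sqrt p)$. As $\lambda(-1)$ is
non-trivial in $H$, this restricts to a non-zero homomorphism on inertia. So
$\eta=\delta_2(w_0)$ is ramified, and \eqref{eq:twist} gives the third item.
\end{proof}

The next lemma lets us realise these local classes globally.

\begin{lemma}
\label{lemma:duality}
Let $E/\Q$ be an elliptic curve. For each place $v$, let
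$\cL_v\subset H^1(\Q_v,E[2])$ be a subgroup equal to its own orthogonal
complement, and let $\cA_v$ be a coset of $\cL_v$ on which $q_v$ vanishes.
Suppose that $\cA_v=\cL_v=H^1_{\ur}$ for almost all $v$. Then the classes in
$H^1(\Q,E[2])$ which lie in $\cA_v$ for all $v$ form a coset of the finite group
\[
\Sel_{\cL}=\{y\in H^1(\Q,E[2])\mid y_v\in\cL_v\text{ for all }v\}.
\]
\end{lemma}
\begin{proof}
We only have to show that one such class exists. Poitou--Tate duality
\cite[Theorem I.4.10]{Milne} gives an exact sequence
\[
H^1(\Q,E[2])\to\bigoplus_vH^1(\Q_v,E[2])/\cL_v\to\Hom(\Sel_{\cL},\F_2),
\]
where the second map is the sum of the local pairings. Write
$\cA_v=\eta_v+\cL_v$, with $\eta_v=0$ for almost all $v$. For
$y\in\Sel_{\cL}$, the pairing of $\eta_v$ with $y_v$ is
\[
q_v(\eta_v+y_v)+q_v(\eta_v)+q_v(y_v)=q_v(y_v).
\]
These are the local invariants of $q(y)\in\Br(\Q)$, so their sum is zero.
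\end{proof}

\begin{prop}
\label{prop:global}
Fix $M\geq3$ and $\kappa\geq0$. There is a constant $C$, and a positive integer
$N$ with no prime factor larger than $M$, with the following property. Let
$f\in V(\Z)$ satisfy $v_p(\Delta(f))\leq\kappa$ for all $p\leq M$, and suppose
that $\Sigma=\{p>M\mid p^2\text{ divides }\Delta(f)\}$ is non-empty. Among the
irreducible $H(\Q)$-orbits over $f$, consider:
\begin{itemize}
\item the set $\cC(f)$ of those containing a point of $W(\Z)$ which is ordinary
at every $p>M$;
\item the set $\cC'(f)$ of those containing a point of $N^{-1}W(\Z)$ which
fails to be ordinary at some $p\in\Sigma$.
\end{itemize}
Then $\#\cC(f)\leq C\cdot\#\cC'(f)$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:proper}, we can choose $N$ independently of $f$ so that
for $p\leq M$, every $H(\Q_p)$-orbit over $f$ meets $N^{-1}W(\Z_p)$. The group
$H$ has class number one. Hence we can move a rational point within its
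$H(\Q)$-orbit so as to prescribe its $H(\Z_p)$-orbit at finitely many primes,
without changing it at the others. If $p^3\mid\Delta(f)$ for some $p\in\Sigma$,
Proposition \ref{prop:local}(4) then gives $\cC(f)\subset\cC'(f)$.

Suppose now that $v_p(\Delta(f))=2$ for all $p\in\Sigma$, and that $\cC(f)$ is
non-empty. Let $E=E_{b(f)}$. We choose local conditions as follows.
\begin{itemize}
\item For $v\in\cS_M$, let $\cA_v=\cL_v$ be a maximal $q_v$-isotropic subspace
containing $\delta(f)$. It is its own orthogonal complement, since $q_v$ is
split.
\item For $p>M$ outside $\Sigma$, let $\cA_p=\cL_p=H^1_{\ur}$.
\item For $p\in\Sigma$, let $\cL_p=H^1_{\ur}$, and let $\cA_p$ be the coset in
Proposition \ref{prop:local}(3).
\end{itemize}
Every class in $\cA_v$ is $\delta_2$ of a $\Q_v$-point over $f$. This follows
from Proposition \ref{prop:orbits}(3) for $v\in\cS_M$, and from Proposition
\ref{prop:local} otherwise. So $q_v$ vanishes on $\cA_v$ and on
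$\delta(f)+\cA_v$.

Lemma \ref{lemma:duality} gives $\#\Sel_{\cL}$ global classes $\delta$ lying in
every $\cA_v$. By the Hasse principle for $\Br(\Q)$, each satisfies
$q(\delta)=q(\delta+\delta(f))=0$, and so defines an $H(\Q)$-orbit over $f$.
This orbit is irreducible: we have $\delta(f)\neq0$ because $\cC(f)$ is
non-empty, while $\delta$ and $\delta+\delta(f)$ are ramified at the primes of
$\Sigma$. By Proposition \ref{prop:local} and the first paragraph, the orbit
belongs to $\cC'(f)$. Thus $\#\cC'(f)\geq\#\Sel_{\cL}$.

On the other hand, for an orbit in $\cC(f)$ the class $\delta_2$ is unramified
outside $\cS_M$, by Proposition \ref{prop:local}(1). Two such classes which
agree at the places of $\cS_M$ differ by an element of $\Sel_{\cL}$. Therefore
\[
\#\cC(f)\leq\#\Sel_{\cL}\cdot\prod_{v\in\cS_M}\#H^1(\Q_v,E[2]),
\]
and the product is bounded in terms of $M$.
\end{proof}

\section{Reduction theory}
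\label{sec:reduction}

Proposition \ref{prop:global} gives no control on the size of the points it
constructs. In this section we show that few of their orbits lie high in the
cusps.

\subsection{Measures on $W$}

Given a symplectic basis $x_1,\dots,x_4,y_1,\dots,y_4$ of $U$ and $S\in\Sym_4$,
put
\[
\iota(S)=\bigwedge_j\Bigl(y_j+\sum_iS_{ij}x_i\Bigr).
\]
The points $a\,\iota(S)$ with $a\neq0$ form an open chart of $W$. We only use
bases made of the standard basis tensors up to sign. Sixteen such charts cover
$W\setminus\{0\}$.

The variety $W\setminus\{0\}$ is homogeneous under $\Sp(U)$, with stabiliser
$\SL_4\ltimes\Sym_4$, so it has an invariant top-degree form $\omega$. The form
$a^4\,da\wedge dS$ is invariant under a parabolic subgroup which is transitive
on the chart. We may therefore take $\omega=\pm a^4\,da\wedge dS$ on every
chart. Let $\mu_v=|\omega|_v$, and let $dg$ be the Haar measure on $G(\Q_v)$
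attached to a generator $\omega_G$ of the invariant top-degree forms over $\Z$.
Then $\vol G(\Z_p)=(1-p^{-2})^3$, and the Tamagawa number of $G$ is
$\vol(G(\Q)\backslash G(\A))=2^3=8$.

\begin{lemma}
\label{lemma:measure}
\begin{enumerate}
\item There is a constant $\mathcal J\in\Q^\times$ such that for every place
$v$ and every measurable $\Phi\geq0$ on $W(\Q_v)$,
\[
\int\Phi\,d\mu_v=|\mathcal J|_v\int_{\cB^\circ(\Q_v)}
\sum_{w\in G(\Q_v)\backslash\pi^{-1}(b)}\frac{1}{\#\Stab_G(w)(\Q_v)}
\int_{G(\Q_v)}\Phi(gw)\,dg\,db.
\]
\item We have $\mu_p(W(\Z_p))=1+O(p^{-2})$, and the subset where
$p^2\mid\Delta$ has measure $O(p^{-2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The fibres of $\pi$ on $W^\circ$ are $G$-orbits with finite stabilisers. So
$\omega=j\cdot\omega_G\wedge dA\wedge dB$ for a nowhere vanishing $G$-invariant
regular function $j$, which must be of the form $\mathcal J\Delta^m$. Both
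$\omega$ and $dA\wedge dB$ have weight $5$ under scaling, so $m=0$. This gives
the first item.

We have $\#\LG(\F_p)=\prod_{i=1}^4(p^i+1)$. Hence the primitive points of
$W(\Z_p)$ have measure
$(1-p^{-1})\prod_{i=1}^4(1+p^{-i})=1+O(p^{-2})$, and by scaling the others have
measure $O(p^{-5})$. The last claim follows from Lemma \ref{lemma:codim}.
\end{proof}

\subsection{Denominators}

For $S\in\Sym_4(\Q)$, let $d(S)$ be the index in $\Z^4$ of
$P_S=\{x\in\Z^4\mid Sx\in\Z^4\}$. The vector $d(S)\iota(S)$ is primitive, so
$a\,\iota(S)$ is integral if and only if $a\in d(S)\Z$. For $a\geq1$, define
\[
r(a)=a^{-4}\,\#\{S\in\Sym_4(\Q)/\Sym_4(\Z)\mid d(S)\text{ divides }a\}.
\]

\begin{lemma}
\label{lemma:denominators}
We have $r(a)=\sum_{l\mid a}h(l)$ for a multiplicative function $h$ which is
supported on squarefull numbers and satisfies $h(l)\ll_\eps l^\eps$. In
particular, $r(a)\ll_\eps a^\eps$ and $\sum_{a\leq x}r(a)\ll x$.
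\end{lemma}
\begin{proof}
The function $r$ is multiplicative. There are exactly $p^4$ matrices of rank at
most one in $\Sym_4(\F_p)$, so $r(p)=1$ and $h(p)=0$.

The class of $S$ is determined by $P_S$ and a symmetric $\Q/\Z$-valued form on
$\Z^4/P_S$. Suppose that this quotient has type
$(p^{k_1},\dots,p^{k_4})$ with $k_1\geq\dots\geq k_4$. There are
$O(p^{3k_1+k_2-k_3-3k_4})$ such sublattices, and $p^{k_1+2k_2+3k_3+4k_4}$ forms
for each. The product is $O(p^{4(k_1+\dots+k_4)})$. Hence $r(p^k)\ll k^4$, and
the lemma follows.
\end{proof}

\subsection{The cusps}

For $t=(t_2,t_3)$, let
$\mathbf a(t)=(\operatorname{diag}(t_2,t_2^{-1}),\operatorname{diag}(t_3,t_3^{-1}))\in H(\R)$.

\begin{lemma}
\label{lemma:skew}
Uniformly in $t_2,t_3\geq1$, we have
\[
\#\{w\in W(\Z)\mid|\mathbf a(t)^{-1}w|\leq Y,\ f_2(w)(e_1)\neq0,\ f_3(w)(e_1)\neq0\}\ll Y^5.
\]
Moreover, $\#\{w\in W(\Z)\mid0<|w|\leq Y\}\ll Y^5$, and bounded subsets of
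$W(\R)$ have finite measure.
\end{lemma}
\begin{proof}
If $S\in\Sym_4(\R)$ has eigenvalues $\lambda_i$, then
$|\iota(S)|=\prod_i(1+\lambda_i^2)^{1/2}$. The Jacobian in Weyl's integration
formula is $\prod_{i<j}|\lambda_i-\lambda_j|\leq\prod_i(1+|\lambda_i|)^3$.
Hence for $R\geq1$, the region $|\iota(S)|\leq R$ has volume
$O(R^4\log^3(2R))=O(R^{9/2})$. The same bound holds for any bounded
neighbourhood of this region, since a bounded change in $S$ moves the
eigenvalues by a bounded amount. Integrating against $a^4\,da$ gives the last
assertion.

For the first, assume by symmetry that $t_2\geq t_3$. Use the chart in which
the $x_j$ span $L\otimes e_1\otimes L$. The condition $f_2(w)(e_1)\neq0$ says
that $w=a\,\iota(S)$ lies in this chart. We have
$\mathbf a(t)^{-1}x_j=s_jx_j$, where $s_j=t_2^{-1}t_3^{\pm1}\leq1$. With
$s=s_1s_2s_3s_4$, we get
\[
\mathbf a(t)^{-1}w=\frac as\,\iota(S'),\qquad S'_{ij}=s_is_jS_{ij}.
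\]
Fix $a$ with $0<|a|\leq sY$, and fix the class of $S$ modulo $\Sym_4(\Z)$. Then
$S'$ runs over a translate of a rectangular lattice with sides at most $1$ and
covolume $s^5$, subject to $|\iota(S')|\leq sY/|a|$. The total number of points
is therefore
\[
\ll\sum_{1\leq a\leq sY}a^4r(a)\,s^{-5}(sY/a)^{9/2}\ll Y^5,
\]
by Lemma \ref{lemma:denominators}. The same argument with $t=(1,1)$ in each of
the sixteen charts gives the second assertion.
\end{proof}

\begin{prop}
\label{prop:cusp}
Let $\Omega\subset V^\circ(\R)$ be compact. For every $R\geq1$ there is a
constant $C_R$ such that, of the irreducible $H(\Z)$-orbits on $W(\Z)$ with
$f_1\in Y\Omega$, all but $O_\Omega(Y^5/R^2)$ contain a point with
$|w|\leq C_RY$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:proper} and the usual fundamental domain for $\PGL_2(\Z)$,
each such orbit has a point $w$ with $|\mathbf a(t)^{-1}w|\ll Y$, where
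$t_2,t_3\geq1$ are powers of $2$. Let $\gamma\in H(\Z)$ be a pair of upper
unitriangular matrices with off-diagonal entries $j_2,j_3$, where
$|j_i|\leq t_i^2$. Then $\mathbf a(t)^{-1}\gamma\,\mathbf a(t)$ is bounded, so
$|\mathbf a(t)^{-1}\gamma w|\ll Y$ as well. Stabilisers in $H$ have order $4$,
so the orbit contains $\gg(t_2t_3)^2$ such points. Being irreducible, they are
all counted by Lemma \ref{lemma:skew}. Thus there are $O(Y^5(t_2t_3)^{-2})$
orbits for each $t$. Those with $\max(t_2,t_3)>R$ number $O(Y^5/R^2)$, and the
others have $|w|\ll_RY$.
\end{proof}

\section{Counting integral points}
\label{sec:counting}

\subsection{Congruence conditions}

Let $\mu_f=\prod_p\mu_p$, which is a finite measure on $W(\widehat\Z)$ by Lemma
\ref{lemma:measure}.

\begin{prop}
\label{prop:equi}
Let $\varphi\in C_c^\infty(W(\R)\setminus\{0\})$, and let
$\Psi\colon W(\widehat\Z)\to[0,1]$ depend only on $w$ modulo $n$. Then
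\[
\sum_{w\in W(\Z)}\varphi(w/Y)\Psi(w)
=Y^5\int\varphi\,d\mu_\infty\int\Psi\,d\mu_f+O_{\varphi,\eps}(n^{11}Y^{9/2+\eps}).
\]
\end{prop}
\begin{proof}
By a partition of unity, we may assume that $\varphi$ is supported in one
chart. We then sum over $w=a\,\iota(S)$ with $|a|\asymp Y$, and we extend
$\Psi$ by zero to non-integral points. Translating $S$ by an element of
$n\Sym_4(\Z)$ amounts to applying an integral symplectic matrix congruent to
$1$ modulo $n$, so it preserves $\Psi$. By Poisson summation, our sum equals
\[
\sum_a\sum_{\chi\in\Hom(\Sym_4(\Z),\Z)}\widehat\varphi_a(\chi/n)\,c(a,\chi),
\qquad
c(a,\chi)=n^{-10}\sum_{S\in\Sym_4(\Q)/n\Sym_4(\Z)}\Psi(a\,\iota(S))\,e^{2\pi i\chi(S)/n}.
\]
Here $\varphi_a(S)=\varphi(a\,\iota(S)/Y)$, and
$\widehat\varphi_a(\chi/n)\ll(1+|\chi|/n)^{-12}$ uniformly in $a$.

Suppose first that $\chi\neq0$. The sum $c(a,\chi)$ is the product of a factor
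at the primes dividing $n$ and of one factor for each $p\nmid n$. A factor is
bounded by $m^4r(m)$, where $m$ is the corresponding part of $|a|$. If
$v_p(a)=1$, $p\nmid n$ and $\chi\not\equiv0\pmod p$, the factor at $p$ is a sum
over the matrices of rank at most one. It equals
\[
1+p\cdot\#\{u\in\PP^3(\F_p)\mid\chi(uu^{t})=0\}-\#\PP^3(\F_p)=O(p^3),
\]
because $u\mapsto\chi(uu^t)$ is a non-zero quadratic form modulo $p$. If $a_1$
is the product of these primes, we get $c(a,\chi)\ll|a|^{4+\eps}/a_1$. Now
$|a|/a_1$ is the product of a squarefull number and a divisor of $n$ times the
content of $\chi$. Therefore
$\sum_a|c(a,\chi)|\ll(n|\chi|)^\eps Y^{9/2+\eps}$, and the terms with
$\chi\neq0$ contribute $O(n^{11}Y^{9/2+\eps})$.

The terms with $\chi=0$ contribute $Y^4\sum_a\psi(a/Y)a^{-4}c(a,0)$, where
$\psi(x)=x^4\int\varphi(x\,\iota(S))\,dS$ has integral
$\int\varphi\,d\mu_\infty$. Write $a=ma'$, where $m>0$ divides a power of $n$
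and $(a',n)=1$. Then
\[
a^{-4}c(a,0)=g(m,a')\,r(|a'|),
\]
where $g(m,a')$ depends only on $m$ and on $a'$ modulo $n$, and
$0\leq g(m,a')\leq r(m)$. Expand $r(|a'|)=\sum_{l\mid a'}h(l)$, and put
$\ol g(m)=n^{-1}\sum_{u\in(\Z/n\Z)^\times}g(m,u)$. For fixed $m$ and $l$, the
remaining sum over $a'/l$ is
\[
\frac{Y\ol g(m)}{ml}\int\psi+O(n\,r(m)).
\]
Only pairs with $ml\ll Y$ occur, and there are $O((nY)^\eps)$ possible values
of $m$. By Lemma \ref{lemma:denominators}, summing the errors and then
extending the main term to all $m$ and $l$ costs $O(n^{1+\eps}Y^{1/2+\eps})$.
Finally, the expression $\mu_p=|a|_p^4\,da\,dS$ shows that $\sum_m\ol g(m)/m$ is
the integral of $\Psi$ over $\prod_{p\mid n}W(\Z_p)$, and that
\[
\sum_{(l,n)=1}\frac{h(l)}l
=\prod_{p\nmid n}\Bigl(1-\frac1p\Bigr)\sum_{k\geq0}\frac{r(p^k)}{p^k}
=\prod_{p\nmid n}\mu_p(W(\Z_p)).\qedhere
\]
\end{proof}

\subsection{Reducible points}
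\label{subs:thin}

We use two facts about a flag variety over $\Q$ of Picard rank one. The number
of its rational points of anticanonical height at most $x$ is asymptotic to a
multiple of $x$ \cite{FMT}. Moreover, a thin subset contains only $o(x)$ of
them, by \cite[\S6.2.4]{Peyre} and \cite[Theorem 1.2]{BL}. The anticanonical
height is $|w|^5$ on $\LG$, for $w$ primitive. On the Grassmannian $\IG$ of
isotropic $3$-planes in $U$ it is $|P|^6$, where $|P|$ is the covolume of the
primitive sublattice $P\subset U$.

\begin{lemma}
\label{lemma:reducible}
The number of $w\in W(\Z)$ with $|w|\leq Y$ which are not irreducible is
$o(Y^5)$.
\end{lemma}
\begin{proof}
Each map $f_i$ is dominant with geometrically irreducible generic fibre, so
the quartic $f_i$ is irreducible over the function field of $W$. Hence the
points in question map to a thin subset of $\LG(\Q)$. This deals with points of
content at most $R$, for any fixed $R$. The others number $O(Y^5/R^4)$ by Lemma
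\ref{lemma:skew}.
\end{proof}

\subsection{A geometric sieve}

\begin{prop}
\label{prop:Ekedahl}
Fix $\eps>0$. The number of $w\in W(\Z)$ with $|w|\leq Y$ which fail to be
ordinary at some prime $p>Y^\eps$ is $o(Y^5)$.
\end{prop}
\begin{proof}
As in Lemma \ref{lemma:reducible}, it suffices to count primitive $w$. Each
corresponds to a Lagrangian sublattice $\Lambda\subset U$. We will count them
along the lines of $\LG$.

Let $P\in\IG(\Q)$. The Lagrangians containing $P$ form a line $\ell_P$. The
lattice $P^\perp/P$ has rank $2$, and it has covolume $1$ for the quotient
metric. Wedging with a generator of $\wedge^3P$ identifies its primitive
vectors $x$ with the primitive $w$ on $\ell_P$, and $|w|=|P||x|$. Recall that a
plane lattice of covolume $c$ has $O(1+\rho^2/c)$ primitive vectors of length
at most $\rho$.

Fix a large $R$. The number of $w$ which contain some $P$ with
$|P|\leq Y^{3/4}/R$ is
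\[
\ll\sum_{|P|\leq Y^{3/4}/R}\Bigl(1+\frac{Y^2}{|P|^2}\Bigr)\ll Y^{9/2}+\frac{Y^5}{R^4}.
\]
We discard these $w$, and show that $o_R(Y^5)$ remain. Let $u_1,\dots,u_4$ be a
reduced basis of a remaining $\Lambda$, in order of increasing length. Then
$|u_1||u_2||u_3|>Y^{3/4}/R$ and $\prod_i|u_i|\ll Y$, so $|u_i|\ll RY^{1/4}$ for
all $i$.

Let $p>Y^\eps$ be a prime at which $w$ is not ordinary, and let $\ol w$ be the
reduction of $w$. For $u\in U\otimes\ol\F_p$, consider the transvection
$\tau_u(z)=z+\langle z,u\rangle u$. It acts on $\wedge^4U$ as $1+N_u$, where
$N_u$ is quadratic in $u$. Define
\[
Z_j=\{w'\in W(\ol\F_p)\mid\Delta(\tau_{z_1}\cdots\tau_{z_j}w')=0
\text{ for all }z_1,\dots,z_j\}.
\]
These sets decrease with $j$, and each is cut out by forms of degree $6$. Two
Lagrangians which meet in dimension $3$ differ by a transvection, so any two
Lagrangians differ by at most four transvections. Hence $Z_4=\{0\}$. Since
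$\ol w\in Z_0$, we have $\ol w\in Z_j\setminus Z_{j+1}$ for some $j\leq3$. Thus
there is a sextic form $\Theta_1$ which vanishes on $Z_j$ but not on some line
of $\LG$ through $\ol w$.

Choose $u_i^*\in U$ with $\langle u_i,u_k^*\rangle=\delta_{ik}$, and put
$u(c)=\sum_ic_iu_i^*$. For $c\neq0$, the vectors $\ol w$ and $N_{u(c)}\ol w$ span
the line attached to $\ol\Lambda\cap u(c)^\perp$, and every line through $\ol w$
arises in this way. So the polynomial
$c\mapsto\Theta_1(\ol w+N_{u(c)}\ol w)$ is non-zero. It has degree at most $12$
and vanishes at $0$, so it is non-zero at some $c\in\{0,\dots,12\}^4$ with
$c\neq0$. For $P=\Lambda\cap u(c)^\perp$ we conclude that
\[
Y^{3/4}/R<|P|\ll R^3Y^{3/4},\qquad \ol w\in Z_j,\qquad
\ell_P\not\subset\PP(Z_j)\text{ modulo }p.
\]
There are $O_R(Y^{9/2})$ lattices $P$ in this range, and the vector
$x\in P^\perp/P$ corresponding to $w$ has $|x|\leq RY^{1/4}$.

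The lines meeting $\PP(Z)$ form a closed subset of $\IG$ over $\Z[1/6]$. By
Lemma \ref{lemma:codim}, its generic fibre has dimension at most
$8+3<12=\dim\IG$. Fix an integral form $\Theta_2$ in the Pl\"ucker coordinates
which vanishes on this subset but not on $\IG_{\Q}$. Then $p\mid\Theta_2(P)$.

By Section \ref{subs:thin}, only $o_R(Y^{9/2})$ of our lattices have
$\Theta_2(P)=0$, and each carries $O_R(Y^{1/2})$ points $w$. If
$\Theta_2(P)\neq0$, there are $O_\eps(1)$ choices for $(p,j)$ once $Y$ is large.
For each, the line $\ell_P$ meets $\PP(Z_j)$ in at most six points, so $x$ lies
in one of at most six sublattices of index $p$. These lattices $P$ therefore
contribute $O_{R,\eps}(Y^{9/2}(1+Y^{1/2-\eps}))$ points, as required.
\end{proof}

\section{Proof of the main results}
\label{sec:final}

\subsection{The tail estimate}

\begin{proof}[Proof of Theorem \ref{theo:tail}]
The locus $\Delta=0$ has measure zero at every place. By Proposition
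\ref{prop:equi} and Lemma \ref{lemma:skew}, we can choose a compact subset
$\Omega\subset W^\circ(\R)$ of the unit ball and an integer $\kappa$ such that,
for large $Y$, all but $Y^5/M$ of the integral points with $|w|\leq Y$ satisfy
\begin{equation}
\label{eq:compact}
w\in Y\Omega,\qquad v_p(\Delta(w))\leq\kappa\ \text{ for all }p\leq M.
\end{equation}
We apply Proposition \ref{prop:equi} with $n=p^2$, together with Lemma
\ref{lemma:measure}. The number of $w\in Y\Omega$ with $p^2\mid\Delta(w)$ for some
$M<p\leq Y^{1/50}$ is at most
\[
\sum_{M<p\leq Y^{1/50}}\Bigl(O(Y^5p^{-2})+O_{\Omega,\eps}(p^{22}Y^{9/2+\eps})\Bigr)
=O(Y^5/M)+o(Y^5).
\]

Let $\cT$ be the set of irreducible $w\in W(\Z)$ which satisfy
\eqref{eq:compact}, are ordinary at every $p>M$, and for which
$\Sigma=\{p>M\mid p^2\text{ divides }\Delta(w)\}$ is a non-empty set of primes
larger than $Y^{1/50}$. By Lemma \ref{lemma:reducible} and Proposition
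\ref{prop:Ekedahl}, it remains to show that $\#\cT=o(Y^5)$. From now on,
implied constants may depend on $M$, $\Omega$ and $\kappa$. Since
$\Delta(w)\ll Y^6$, we have $\sum_{p\in\Sigma}v_p(\Delta(w))=O(1)$ for
$w\in\cT$.

We claim that each $H(\Q)$-orbit contains $O(1)$ points of $\cT$. Fix
$w\in\cT$, and suppose that $hw\in\cT$ with $h\in H(\Q)$. For $v\in\cS_M$, Lemma
\ref{lemma:proper} confines $h$ to a fixed compact subset of $H(\Q_v)$. Now
apply Lemma \ref{lemma:neighbours} to $f_2(w)$ and $f_3(w)$. It shows that $h$
lies in one of $O(1)$ cosets of $H(\Z_p)$ for $p\in\Sigma$, and in $H(\Z_p)$ for
all other $p>M$. So $h$ lies in one of $O(1)$ cosets of $H(\Z)$ and in a fixed
compact subset of $H(\R)$, which proves the claim.

By Proposition \ref{prop:global}, we obtain
\[
\#\cT\ll\sum_{f\in f_1(\cT)}\#\cC(f)\ll\sum_{f\in f_1(\cT)}\#\cC'(f).
\]
Scaling by $N$, the last sum is at most the number of irreducible
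$H(\Z)$-orbits on $W(\Z)$ which have $f_1\in NYf_1(\Omega)$ and fail to be
ordinary at some $p>Y^{1/50}$. By Propositions \ref{prop:cusp} and
\ref{prop:Ekedahl}, this number is $O(Y^5/R^2)+o_R(Y^5)$ for every $R\geq1$.
Letting $R\to\infty$ finishes the proof.
\end{proof}

\subsection{A squarefree sieve}

Let $W^{\mathrm{sf}}_p=\{w\in W(\Z_p)\mid p^2\nmid\Delta(w)\}$.

\begin{cor}
\label{cor:sieve}
For each $v\in\cS_M$, let $\Phi_v\geq0$ be a compactly supported function on
$W^\circ(\Q_v)$, smooth if $v=\infty$ and locally constant otherwise. For $p>M$,
let $\Phi_p$ be the characteristic function of $W_p^{\mathrm{sf}}$. Then
\[
\lim_{Y\to\infty}Y^{-5}\sum_{w\in W(\Q)\text{ irreducible}}
\Phi_\infty(w/Y)\prod_p\Phi_p(w)=\prod_v\int\Phi_v\,d\mu_v.
\]
\end{cor}
\begin{proof}
Rescaling $w$ by a product of primes $p\leq M$ changes neither side, by the
product formula. So we may assume that each $\Phi_p$ is supported in $W(\Z_p)$.
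For $M'>M$, impose the conditions $p^2\nmid\Delta$ only for $M<p\leq M'$. The
resulting limit is given by Proposition \ref{prop:equi} and Lemma
\ref{lemma:reducible}. By Theorem \ref{theo:tail} and Lemma
\ref{lemma:measure}, the remaining conditions change both sides by $O(1/M')$.
\end{proof}

\subsection{The second moment}

For a family $\cF$ defined by local conditions, let $\cF_\infty$ be the set of
$b\in\R^2$ with $\Ht(b)<1$ that satisfy the sign condition, and put
$\vol(\cF)=\prod_v\vol(\cF_v)$. In the next proposition, the sets $\cF_p$ are as
for a large family, except that they need not be closed or of positive measure.

\begin{prop}
\label{prop:lower}
We have
\[
\liminf_{X\to\infty}X^{-5/6}\sum_{E\in\cF,\ \Ht(E)<X}\tri(E)\geq8\vol(\cF).
\]
\end{prop}
\begin{proof}
Put $Y=X^{1/6}$. Take $M\geq3$ so large that for $p>M$ we have
$|\mathcal J|_p=1$ and $\cF_p$ contains all $b$ with $p^2\nmid\Delta(b)$. For
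$v\in\cS_M$, let $\theta_v$ be a smooth or locally constant function with values
in $[0,1]$, with compact support in the interior of
$\cF_v\cap\cB^\circ(\Q_v)$.

Write $O(\Phi)(w)=\int_{G(\Q_v)}\Phi(gw)\,dg$. By Lemma \ref{lemma:proper},
there is a test function $\Phi'\geq0$ with $O(\Phi')>0$ above the support of
$\theta_v$. Let $\Phi_v$ equal $(\theta_v\circ\pi)\Phi'/O(\Phi')$ at the soluble
points above that support, and zero elsewhere. Then $O(\Phi_v)$ equals
$\theta_v\circ\pi$ at soluble points and vanishes at all others. By Proposition
\ref{prop:orbits} and Lemma \ref{lemma:measure},
\begin{equation}
\label{eq:mass}
\int\Phi_v\,d\mu_v=|\mathcal J|_v\int\theta_v(b)
\left(\frac{\#E_b(\Q_v)/2E_b(\Q_v)}{\#E_b[2](\Q_v)}\right)^2db
=|\mathcal J|_v\,|2|_v^{-2}\int\theta_v.
\end{equation}
For $p>M$, let $\Phi_p$ be the characteristic function of $W^{\mathrm{sf}}_p$.
By Lemma \ref{lemma:neighbours}, $O(\Phi_p)$ is at most $\vol G(\Z_p)\leq1$. It
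is supported on soluble points whose invariants lie in $\cF_p$.

For $g\in G(\A)$, define
\[
\mathcal N(g,Y)=\sum_{w\in W(\Q)\text{ irreducible}}
\Phi_\infty(g_\infty^{-1}w/Y)\prod_p\Phi_p(g_p^{-1}w).
\]
We integrate over $G(\Q)\backslash G(\A)$ and unfold. An orbit $G(\Q)w$
contributes
\[
\frac{1}{\#\Stab_G(w)(\Q)}\,O(\Phi_\infty)(w/Y)\prod_pO(\Phi_p)(w)\leq1.
\]
This vanishes unless $w$ is everywhere locally soluble and $b=\pi(w)$ is a
minimal pair with $E_b\in\cF$ and $\Ht(b)<X$. Therefore
\[
\sum_{E\in\cF,\ \Ht(E)<X}\tri(E)\geq\int_{G(\Q)\backslash G(\A)}\mathcal N(g,Y)\,dg.
\]
Every class in $G(\Q)\backslash G(\A)$ has a representative
$g\in G(\R)G(\widehat\Z)$. For such $g$, Corollary \ref{cor:sieve} shows that
$Y^{-5}\mathcal N(g,Y)\to\prod_v\int\Phi_v\,d\mu_v$. By Fatou's lemma, the lower
limit in the statement is at least
\[
8\prod_v\int\Phi_v\,d\mu_v=8\,\bigl(1+O(1/M)\bigr)\prod_{v\in\cS_M}\int\theta_v.
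\]
Here we used \eqref{eq:mass}, the product formula and Lemma
\ref{lemma:measure}(2). We conclude by letting $\int\theta_v$ tend to
$\vol(\cF_v)$, and then letting $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By \cite[\S3]{BS}, a large family $\cF$ contains $(\vol(\cF)+o(1))X^{5/6}$
curves of height less than $X$, and the average of $\#\Sel_2E$ over them tends
to $3$. In view of \eqref{eq:tri}, we must show that the average of $\tri(E)$
tends to $8$. Proposition \ref{prop:lower} gives the lower bound. For the family
$\cF_{\mathrm{all}}$ of all curves, the upper bound is equivalent to
\cite[Theorem 1.1]{BSS}.

Now let $\cF$ be any large family. The curves which violate one of its
conditions at a place of $\cS_M$ form a finite disjoint union of families to
which Proposition \ref{prop:lower} applies. Their total volume tends to
$\vol(\cF_{\mathrm{all}})-\vol(\cF)$ as $M\to\infty$. Subtracting their
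contribution from the asymptotic for $\cF_{\mathrm{all}}$ gives the upper bound
for $\cF$. Hence the average of $(\#\Sel_2E)^2$ tends to $8+3\cdot3-2=15$.
\end{proof}

\end{document}
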